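\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,algorithm,algpseudocode}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\lp}{\mathrm{lp}}
\newcommand{\topk}{\mathrm{top}_k}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calL}{\mathcal{L}}

\title{Simultaneously Approximating All Norms for\\ Hierarchical Correlation Clustering and Tree Fitting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cao, Li and Ye~\cite{CLY} showed that every correlation clustering instance has one partition that is within a constant factor of optimal for all monotone symmetric norms of the per-vertex disagreements. We prove the same for whole hierarchies, with a constant independent of the number of levels. The hierarchy can be found in deterministic polynomial time.

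The result extends to fitting distances by ultrametrics and by tree metrics. Charge each point the sum of the $p$-th powers of the errors in its distances. We compute one tree that, after taking $p$-th roots, is an $O(p^4)$-approximation for every monotone symmetric norm of these charges. For $p=2$, this tree is a constant-factor approximation both for the least-squares problem of Cavalli-Sforza and Edwards and for the squared error of the worst-fitted point. The best published ratio for least squares alone was $O(\sqrt{\log n\log\log n})$.

Our guarantee covers the $\ell_q$ norm of the per-point $\ell_p$ errors for all $q\ge p$. We show that adding any $q<p$ forces a polynomial loss.
\end{abstract}

\section{Introduction}

Correlation clustering, introduced by Bansal, Blum and Chawla~\cite{BBC}, asks for a partition that agrees with pairwise similarity information. The input is a graph $(V,E)$ on $n$ vertices. A pair is in disagreement if it is an edge between two clusters or a non-edge inside a cluster, and the classical objective is the number of such pairs.

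A small total may hide a few vertices that are served very badly. Puleo and Milenkovic~\cite{PM} therefore proposed minimizing a norm of the vector that counts the disagreements at each vertex. After work of Charikar, Gupta and Schwartz~\cite{CGS}, Kalhan, Makarychev and Zhou~\cite{KMZ} obtained a $5$-approximation for each $\ell_p$ norm, by an LP rounding that loses a factor of at most $5$ at every vertex. Davies, Moseley and Newman~\cite{DMN} discovered that the norm need not be chosen in advance: one partition is an $O(1)$-approximation for all $\ell_p$ norms. Cao, Li and Ye~\cite{CLY} extended this to all monotone symmetric norms, with ratio $63.3$.

Many applications call for a hierarchy. In \emph{hierarchical correlation clustering}~\cite{AC,CDKPT}, we are given graphs $(V,E_1),\dots,(V,E_L)$ and weights $\delta_1,\dots,\delta_L>0$. A solution is a \emph{hierarchy} $H=(\calC_1,\dots,\calC_L)$, a sequence of partitions in which each refines the next. The cost of a vertex is
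\[
\cost_H(v)=\sum_{s=1}^L\delta_s\cdot\bigl|\{u\ne v: uv\text{ is in disagreement between }\calC_s\text{ and }E_s\}\bigr|.
\]
This problem is closely tied to \emph{numerical taxonomy}, where measured distances $D:\binom V2\to\R_{>0}$ are to be fitted by an ultrametric or a tree metric $T$. For an exponent $p\geq 1$, the cost of a point is
\[
\cost_T(v)=\sum_{u\ne v}|T(u,v)-D(u,v)|^p.
\]
Minimizing the sum of these costs is the $\ell_p$ fitting problem. The least-squares case $p=2$ was posed by Cavalli-Sforza and Edwards~\cite{CE} in 1967.

Ailon and Charikar~\cite{AC} gave an $O((\log n\log\log n)^{1/p})$-approximation for $\ell_p$ fitting. Cohen-Addad, Das, Kipouridis, Parotsidis and Thorup~\cite{CDKPT} obtained the first constant ratio for $p=1$ and for hierarchical correlation clustering, and they left $p=2$ open. An, Kao, Lee and Lee~\cite{AKLL} reduced the constant for hierarchical correlation clustering to $25.7846$. All of these results concern the sum of the costs. We know of no published constant-factor guarantee for any other norm of the per-vertex costs of a hierarchy.

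\subsection{Our results}

We show that the simultaneous approximation of~\cite{DMN,CLY} holds in all of these settings.

\begin{definition}
A solution $T$ is a \emph{simultaneous $\alpha$-approximation} if
\[
f(\cost_T)^{1/p}\le\alpha\cdot f(\cost_{T^*})^{1/p}
\]
for every monotone symmetric norm $f$ and every solution $T^*$. For hierarchical correlation clustering we take $p=1$.
\end{definition}

\begin{theorem}\label{thm:hcc}
A simultaneous $O(1)$-approximation for hierarchical correlation clustering exists and can be computed in deterministic polynomial time.
\end{theorem}

\begin{theorem}\label{thm:fit}
For every fixed integer $p\ge1$, a simultaneous $O(p^4)$-approximation for fitting $D$ by an ultrametric can be computed in deterministic polynomial time. The same holds for fitting $D$ by a tree metric.
\end{theorem}

We take $p$ to be an integer only so that the arithmetic is exact. To see what the theorem gives, let $\|T-D\|_{p,q}$ be the $\ell_q$ norm of the vector $(\cost_T(v)^{1/p})_{v\in V}$. Then $q=p$ is the $\ell_p$ fitting objective, up to scaling, and $q=\infty$ is the error of the worst point. Taking $f=\ell_{q/p}$ shows that one tree is an $O(p^4)$-approximation for all $q\in[p,\infty]$. This range cannot be enlarged.

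\begin{theorem}\label{thm:lower}
Let $1\le q<p<\infty$. For infinitely many $n$ there is an input on $n$ points for which every solution loses a factor $\Omega(n^{(1/q-1/p)/2})$ in one of the objectives $\|\cdot\|_{p,p}$ and $\|\cdot\|_{p,q}$. This holds both for ultrametrics and for tree metrics. It also holds with $\|\cdot\|_{q,q}$ in place of $\|\cdot\|_{p,q}$.
\end{theorem}

The last sentence shows that the exponent $p$ does have to be chosen in advance.

Our main tool is a hierarchical counterpart of the per-vertex rounding of~\cite{KMZ}. It applies to the LP of Ailon and Charikar, which we recall in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:round}
Let $\kappa=10^5p^2$. Given any feasible LP solution $x$, one can compute in deterministic polynomial time a hierarchy $H$ such that $\cost_H(v)\le\kappa^p\,\cost_x(v)$ for every $v\in V$.
\end{theorem}

Up to the values of the constants, these results go beyond earlier work in three ways.
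\begin{enumerate}
\item The simultaneous guarantee of~\cite{CLY} extends from one level to any number of levels, and to tree metrics.
\item The constant ratio of~\cite{CDKPT} extends from the sum of the costs to all monotone symmetric norms, with a single solution.
\item Both extensions hold for every fixed $p$, including least squares.
\end{enumerate}
Our constants are large, and we have not tried to optimize them. In the special cases they treat, \cite{CLY} and~\cite{AKLL} give much better ratios. Our algorithms also solve linear programs, and we do not give a parallel implementation like that of~\cite{CLY}.

\subsection{Overview of Techniques}

We follow the plan of~\cite{DMN,CLY}: find one fractional solution that is good for every top-$k$ norm, and round it with a per-vertex guarantee. In a hierarchy, both steps must keep small errors at many levels from accumulating on one vertex.

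Accumulation occurs even in the ultrametric of minimum total error. Take $p=1$, a huge number $\Lambda$, and groups $S_0,\dots,S_m$ with $|S_j|=3^j$. Let the distance be $1$ inside each group, $j\Lambda$ between $S_{j-1}$ and $S_j$, and $j\Lambda+3^{-j}$ between $S_i$ and $S_j$ for $i<j-1$. An ultrametric whose errors are small compared to $\Lambda$ uses a single value between $S_j$ and all earlier groups. The total error is minimized by the values $j\Lambda$, and then the point of $S_0$ has cost $m-1=\Omega(\log n)$. With the values $j\Lambda+3^{-j}$, every point has cost at most $4/3$.

\paragraph{A fractional solution for all norms.}
For each threshold in a geometric sequence, consider the hierarchy with the fewest vertices whose cost exceeds that threshold. We go through the thresholds in increasing order and graft pieces of the next hierarchy onto the current one. Each piece is attached at a random well-served vertex, and the attachments are balanced so that no vertex is used too heavily in expectation. Each step moves few vertices, and the errors form a geometric series. This argument only has to show existence, because an LP then finds a fractional solution that is as good.

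\paragraph{Per-vertex rounding.}
We merge clusters bottom-up, keeping most of each cluster in a small LP ball around a \emph{root}. Bottom-up merging guided by such cores is due to~\cite{CDKPT} and is also used in~\cite{AKLL}. It serves a typical member of a cluster well. However, the root moves slightly at every merge, and it may drift far from an early member.

We control this with a look-ahead rule. A vertex may become a root at level $s$ only if its LP ball is mostly well separated from the other vertices over \emph{every} interval of levels starting at $s$. The levels that the rule skips are paid for by a covering argument in the style of Riesz's rising sun lemma~\cite{Riesz}. To pay for the drift, we record the successive roots of a vertex and shortcut this sequence to an induced path. The look-ahead rule forces the costs to decay geometrically along that path.

\paragraph{Tree metrics.}
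The reduction from tree metrics to ultrametrics of Agarwala, Bafna, Farach, Paterson and Thorup~\cite{ABFPT} measures depths from one input point. A single wrong distance to that point can ruin the cost of a vertex. We instead estimate depths from a centroid, using quantiles.

\paragraph{Organization.}
Section~\ref{sec:prelim} gives a common formulation of the problems. Section~\ref{sec:topk} proves Theorem~\ref{thm:hcc} and the ultrametric case of Theorem~\ref{thm:fit}, assuming Theorem~\ref{thm:round}, which is proved in Section~\ref{sec:round}. Section~\ref{sec:tree} treats tree metrics, and Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}.

\section{Preliminaries}\label{sec:prelim}

A norm $f$ is \emph{monotone} if $0\le a\le b$ implies $f(a)\le f(b)$, and \emph{symmetric} if it is invariant under permutations of the coordinates. We write $\topk(a)$ for the sum of the $k$ largest coordinates of $a$, and $\one_X$ for the indicator vector of $X\subseteq V$. All $O(\cdot)$ terms hide absolute constants.

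\paragraph{A common formulation.}
Fix real numbers $d_0<\dots<d_L$ and put $\delta_s=d_s-d_{s-1}$. We identify a hierarchy $H$ with the function
\[
H(u,v)=d_0+\sum_{s:\ \calC_s\text{ separates }u,v}\delta_s.
\]
On pairs of distinct vertices, these are exactly the symmetric functions with values in $\{d_0,\dots,d_L\}$ that satisfy the \emph{ultrametric inequality} $H(u,v)\le\max\{H(u,w),H(w,v)\}$. Each pair $uv$ has a penalty function $\pi_{uv}$ such that
\begin{equation}\label{eq:penalty}
|\pi_{uv}(a)-\pi_{uv}(b)|\le|a-b|\le\pi_{uv}(a)+\pi_{uv}(b)\qquad\text{for all }a,b\in\{d_0,\dots,d_L\}.
\end{equation}
We set $\cost_H(v)=\sum_{u\ne v}\pi_{uv}(H(u,v))^p$ and $\opt_k=\min_H\topk(\cost_H)$.

For hierarchical correlation clustering, $\pi_{uv}(d_j)$ is the weight of the levels at which $uv$ is in disagreement when it is separated at exactly the first $j$ levels. Then~\eqref{eq:penalty} is the triangle inequality for a weighted Hamming distance.

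For ultrametric fitting, the $d_j$ are the distinct values of $D$, and $\pi_{uv}(a)=|a-D(u,v)|$. Rounding each value of an ultrametric to the nearest $d_j$, with ties broken downwards, preserves the ultrametric inequality and at most doubles each error. So restricting to these values loses a factor of at most $2$. Nothing here requires $D$ or the fitted values to be positive, a fact we use in Section~\ref{sec:tree}.

\paragraph{The LP.}
The relaxation of~\cite{AC} has a pseudometric $x^s$ on $V$ for each level $s\in[L]$, subject to
\[
1\ge x^1_{uv}\ge x^2_{uv}\ge\dots\ge x^L_{uv}\ge0.
\]
For $u\neq v$, let $X_{uv}$ be a random variable on $\{d_0,\dots,d_L\}$ with $\Pr[X_{uv}\ge d_s]=x^s_{uv}$ for all $s\in[L]$. Define
\[
\cost_x(v)=\sum_{u\ne v}\E\,\pi_{uv}(X_{uv})^p.
\]
This is an affine function of $x$. The separation probabilities of a random hierarchy $H$ form a feasible solution with $\cost_x=\E\,\cost_H$.

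We use two standard facts.

\begin{lemma}[see~\cite{CS,CLY}]\label{lem:major}
If $a,b\in\R^n_{\ge0}$ and $\topk(a)\le\topk(b)$ for all $k$, then $f(a)\le f(b)$ for every monotone symmetric norm $f$.
\end{lemma}

\begin{theorem}[Doob's maximal inequality~\cite{Doob}]\label{thm:doob}
Let $\calL$ be a laminar family of subsets of $V$, and let $g\in\R^V_{\ge0}$. Let $Mg(y)$ be the largest average of $g$ over a member of $\calL$ containing $y$, or $0$ if there is none. If $1/p+1/p'=1$, then $\|Mg\|_{p'}\le p\|g\|_{p'}$.
\end{theorem}

\section{Simultaneous Approximation for Top-$k$ Norms}\label{sec:topk}

\subsection{Algorithm}

Algorithm~\ref{alg:main} solves $n+1$ linear programs and rounds the last solution. The programs have polynomial size because $\topk(a)=\min_t\bigl(kt+\sum_v\max\{a_v-t,0\}\bigr)$.

\begin{algorithm}[ht]
\caption{One hierarchy for all norms}\label{alg:main}
\begin{algorithmic}[1]
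\State For each $k\in[n]$, compute $\lp_k=\min_x\topk(\cost_x)$ over feasible LP solutions $x$.
\State Find a feasible $x$ with $\topk(\cost_x)\le(256\kappa)^p\,\lp_k$ for all $k\in[n]$.
\State Round $x$ using Theorem~\ref{thm:round}.
\end{algorithmic}
\end{algorithm}

The rest of this section shows that the second step succeeds.

\begin{lemma}\label{lem:exist}
There is a random hierarchy $Q$ with $\topk(\E\,\cost_Q)\le256^p\,\opt_k$ for all $k\in[n]$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:hcc}, and of Theorem~\ref{thm:fit} for ultrametrics]
Theorem~\ref{thm:round} gives $\lp_k\le\opt_k\le\kappa^p\lp_k$. By Lemma~\ref{lem:exist}, the second step of the algorithm is feasible. The output $H$ satisfies $\topk(\cost_H)\le(256\kappa^2)^p\,\opt_k$ for all $k$. By Lemma~\ref{lem:major}, it is a simultaneous $256\kappa^2$-approximation in the common formulation, and $256\kappa^2=O(p^4)$.
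\end{proof}

\subsection{Grafting one hierarchy onto another}

For a random hierarchy $Q$, write $\rho_Q(v)=(\E\,\cost_Q(v))^{1/p}$.

\begin{lemma}\label{lem:graft}
Let $Q$ be a random hierarchy, $P$ a fixed hierarchy, and $Z\subseteq V$. There are a fixed set $R\supseteq V\setminus Z$ with $|R|\le2|V\setminus Z|$ and a random hierarchy $Q'$ such that
\begin{enumerate}[label=(\alph*)]
\item $Q'(u,v)=Q(u,v)$ for all $u,v\notin R$;
\item $\rho_{Q'}(v)\le\rho_P(v)+2\max_{z\in Z}\bigl(\rho_Q(z)+\rho_P(z)\bigr)$ for all $v\in V$, where an empty maximum is $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Count $V$ and all singletons among the clusters of $P$. Call a cluster \emph{poor} if fewer than half of its vertices lie in $Z$. Let $R$ be the union of the maximal poor clusters. It contains $V\setminus Z$ and has at most twice its size. If $V$ is poor, take $Q'=P$. Assume from now on that it is not.

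We partition $V$ into \emph{blocks} of two kinds.
\begin{itemize}
\item Each maximal poor cluster $C$ is a block. Let $C^+$ be the smallest cluster strictly containing $C$, and let $\sigma(C)$ be the common value of $P$ between $C$ and $C^+\setminus C$.
\item Each vertex $v\notin R$ forms a block $C=\{v\}$, with $C^+=C$ and $\sigma(C)=d_0$.
\end{itemize}
In both cases $C^+$ is not poor. Moreover, $P\le\sigma(C)$ inside $C^+$, and $P\ge\sigma(C)$ between $C$ and $V\setminus C$.

Give each vertex of $Z$ capacity $2$. Process the blocks in increasing order of $|C^+|$, and spread a mass of $|C|$ over the unused capacity in $C^+\cap Z$. This is always possible. Indeed, the total capacity there is at least $|C^+|$, and by laminarity the earlier blocks that used it lie in $C^+\setminus C$. Now let each block pick an \emph{anchor} $\varphi(C)\in C^+\cap Z$ with probability proportional to the mass it placed there, independently of $Q$ and of the other blocks. Thus
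\begin{equation}\label{eq:load}
\sum_C|C|\cdot\Pr[\varphi(C)=z]\le2\qquad\text{for every }z\in Z.
\end{equation}

Write $\sigma_v$ and $\varphi_v$ for the values of the block containing $v$. Inside each block let $Q'=P$. For $u,v$ in different blocks let
\[
Q'(u,v)=\max\{\sigma_u,\ \sigma_v,\ Q(\varphi_u,\varphi_v)\}.
\]
A triple in three different blocks inherits the ultrametric inequality from $Q$. If exactly two vertices $u,v$ of a triple share a block, their distances to the third are equal and at least $\sigma_u\ge P(u,v)$. So $Q'$ is a hierarchy, and (a) holds.

For $u,v$ in different blocks we have $P(u,\varphi_u)\le\sigma_u\le P(u,v)$, and likewise for $v$. The ultrametric inequality then gives $P(u,v)=\max\{\sigma_u,\sigma_v,P(\varphi_u,\varphi_v)\}$. Hence
\[
|Q'(u,v)-P(u,v)|\le|Q(\varphi_u,\varphi_v)-P(\varphi_u,\varphi_v)|.
\]
Conditioning on $\varphi_v$ and using independence and~\eqref{eq:load}, we get
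\[
\sum_u\E|Q'(u,v)-P(u,v)|^p\le2\max_{z\in Z}\sum_y\E|Q(y,z)-P(y,z)|^p.
\]
By~\eqref{eq:penalty}, every pair satisfies $\pi(Q')\le\pi(P)+|Q'-P|$ and $|Q-P|\le\pi(Q)+\pi(P)$. Minkowski's inequality now gives (b).
\end{proof}

\subsection{Bounding the top-$k$ cost}

\begin{proof}[Proof of Lemma~\ref{lem:exist}]
For an integer $i$, let $t_i=4^i$. Let $P_i$ be a hierarchy with the fewest vertices of cost above $t_i^p$. Let $k_i$ be their number and $G_i$ the set of all other vertices. The sequence $k_i$ is non-increasing. Choose $i_0$ so that $t_{i_0}^p$ is below every positive cost in every hierarchy, and choose $i_1>i_0$ with $k_{i_1}=0$.

Put $Q_{i_0}=P_{i_0}$. For $i_0<i\le i_1$, obtain $Q_i$ and $R_i$ by applying Lemma~\ref{lem:graft} to $Q_{i-1}$, $P_i$ and $Z=G_{i-1}\cap G_i$. Then $|R_i|\le4k_{i-1}$, and by induction
\begin{equation}\label{eq:good}
\rho_{Q_i}(v)\le t_i+2(6t_{i-1}+t_i)=6t_i\qquad\text{for all }v\in G_i.
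\end{equation}

Let $Q=Q_{i_1}$. The \emph{index} of a pair is the last $i$ for which $R_i$ contains one of its ends, or $i_0$ if there is no such $i$. A pair of index $i$ has the same value in $Q$ as in $Q_i$. Both of its ends lie in $G_i$, because either $i=i_1$ or they avoid $R_{i+1}\supseteq V\setminus G_i$.

Write $\E\,\cost_Q=\sum_ic_i$, where $c_i$ is the contribution of the pairs of index $i$. We have $c_{i_0}=0$ by the choice of $i_0$. For $i>i_0$, every coordinate of $c_i$ is at most $(6t_i)^p$ by~\eqref{eq:good}. Every pair of index $i$ meets $R_i$, so the coordinates of $c_i$ sum to at most $2|R_i|(6t_i)^p$. Therefore
\[
\topk(\E\,\cost_Q)\le8\cdot24^p\sum_{i>i_0}t_{i-1}^p\min\{k,k_{i-1}\}.
\]
In any hierarchy, the $j$-th largest cost exceeds $t_{i-1}^p$ whenever $j\le k_{i-1}$. Since the thresholds are geometric, this cost is at least $\frac34\sum_{i:\,j\le k_{i-1}}t_{i-1}^p$. Summing over $j\le k$ gives
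\[
\sum_{i>i_0}t_{i-1}^p\min\{k,k_{i-1}\}\le\tfrac43\opt_k.
\]
The lemma follows because $\frac{32}3\cdot24^p\le256^p$.
\end{proof}

\section{Rounding}\label{sec:round}

In this section we prove Theorem~\ref{thm:round}. Fix a feasible solution $x$. Distances at level $s$ are measured in $x^s$, so they never increase with $s$.

\subsection{Rounding Algorithm}

Let $r=1/13$. The \emph{ball}, \emph{outer ball} and \emph{annulus} of $v$ at level $s$ are
\[
B_s(v)=\{u:x^s_{uv}\le r\},\qquad O_s(v)=\{u:x^s_{uv}<12r\},\qquad A_s(v)=O_s(v)\setminus B_s(v).
\]
Call $v$ \emph{pure} at level $s$ if $|A_s(v)|\le|B_s(v)|/3$. Let $I_v$ be the set of levels at which $v$ is impure. At a given level, two vertices are \emph{close} if their distance is at most $2r$, \emph{far} if it is at least $11r$, and at \emph{middle distance} otherwise.

\begin{lemma}\label{lem:mid}
If $u$ and $v$ are at middle distance at level $s$, then $B_s(u)\subseteq A_s(v)$. If in addition $u$ is pure, then $|B_s(u)|\ge3|B_s(v)|$, the vertex $v$ is impure, and $|O_s(u)|\le\frac43|O_s(v)|$.
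\end{lemma}

\begin{proof}
The inclusion is the triangle inequality, and it also holds with $u$ and $v$ exchanged. If $u$ is pure, then $|A_s(v)|\ge|B_s(u)|\ge3|A_s(u)|\ge3|B_s(v)|$ and $|O_s(u)|\le\frac43|B_s(u)|\le\frac43|O_s(v)|$.
\end{proof}

For a set $S$ of levels, define
\[
\Psi_v(S)=\Bigl\|\sum_{s\in S}\delta_s\one_{O_s(v)}\Bigr\|_p.
\]
This is the error at $v$ caused by misplacing its whole outer ball at every level of $S$. Call $v$ \emph{active} at level $s$ if
\begin{equation}\label{eq:active}
\Psi_v([s,t]\cap I_v)\le\tfrac1{24}\,\Psi_v([s,t]\setminus I_v)\qquad\text{for every level }t\ge s.
\end{equation}

\begin{algorithm}[ht]
\caption{Per-vertex rounding}\label{alg:round}
\begin{algorithmic}[1]
\State For each $v\in V$, create the cluster $\{v\}$ with root $v$.
\For{$s=1,\dots,L$}
\State Choose a maximal set of active vertices, no two of them close. Call them \emph{centers}.
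\For{each center $z$}
\State Unite the current clusters whose roots are within distance $4r$ of $z$.
\State Replace them by their union, a newly created cluster with root $z$.
\EndFor
\State Let $\calC_s$ be the current partition.
\EndFor
\end{algorithmic}
\end{algorithm}

Taking $t=s$ in~\eqref{eq:active} shows that active vertices are pure. By Lemma~\ref{lem:mid}, the centers of a level are pairwise far, so no root is within $4r$ of two of them. Algorithm~\ref{alg:round} is therefore well defined, and it runs in polynomial time. A root need not belong to its cluster.

\subsection{Approximation Ratio}

\paragraph{Analysis framework.}
Fix a vertex $w$ for the rest of the section. Let $K_s$ be its cluster in $\calC_s$ and $z_s$ the root of that cluster, with $z_0=w$. Put
\[
\Theta=\Bigl\|\sum_s\delta_s\one_{A_s(w)}\Bigr\|_p\qquad\text{and}\qquad\Gamma=\Psi_w(I_w).
\]
The LP pays for $\Theta$. We will show that the clusters of $w$ follow its balls up to a comparable error.

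\begin{lemma}\label{lem:main}
$\bigl\|\sum_s\delta_s\one_{K_s\triangle B_s(w)}\bigr\|_p\le1400p^2\,\Theta$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
For $y\ne w$, write $X=X_{wy}$, $\pi=\pi_{wy}$ and $\gamma_y=(\E\,\pi(X)^p)^{1/p}$. Then $\|\gamma\|_p^p=\cost_x(w)$. Define
\[
\hi_y=d_0+\sum_{s:\,y\notin B_s(w)}\delta_s,\qquad\lo_y=d_0+\sum_{s:\,y\notin O_s(w)}\delta_s.
\]
For each $a\in\{\lo_y,\hi_y\}$, both $\Pr[X\ge a]$ and $\Pr[X\le a]$ are at least $r$. If $X'$ is an independent copy of $X$, then by~\eqref{eq:penalty},
\[
r\,\E|X-a|^p\le\E|X-X'|^p\le(2\gamma_y)^p.
\]
So $(\E|X-a|^p)^{1/p}\le26\gamma_y$, which gives $\pi(\hi_y)\le27\gamma_y$ and $\hi_y-\lo_y\le52\gamma_y$. The second bound implies $\Theta\le52\|\gamma\|_p$. The output $H$ satisfies
\[
\pi(H(w,y))\le\pi(\hi_y)+|H(w,y)-\hi_y|\le27\gamma_y+\sum_s\delta_s\one_{K_s\triangle B_s(w)}(y).
\]
By Lemma~\ref{lem:main}, $\cost_H(w)^{1/p}\le(27+52\cdot1400p^2)\|\gamma\|_p\le\kappa\|\gamma\|_p$.
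\end{proof}

\subsection{Two analytic tools}

For a set $S$ of levels let $\delta(S)=\sum_{s\in S}\delta_s$. For a positive function $\nu$ on the levels, define
\[
\Psi(\nu,S)=\Bigl(\int_0^\infty\delta(\{s\in S:\nu(s)>\xi\})^p\,d\xi\Bigr)^{1/p}.
\]
If $\nu(s)=|X_s|$ for nested sets $X_s$, then listing the vertices so that each $X_s$ is a prefix shows that $\Psi(\nu,S)=\|\sum_{s\in S}\delta_s\one_{X_s}\|_p$. In particular, $\Psi_v$ is the case $\nu(s)=|O_s(v)|$. The $k$-th \emph{class} of $\nu$ is the set of levels with $2^k\le\nu(s)<2^{k+1}$.

\begin{lemma}\label{lem:psi}
The quantity $\Psi(\nu,S)$ is monotone in $S$ and has the following properties.
\begin{enumerate}[label=(\alph*)]
\item If $\nu\le c\nu'$ on $S$ for some $c\ge1$, then $\Psi(\nu,S)\le c\,\Psi(\nu',S)$.
\item If $S$ is a disjoint union of sets $S_i$, then $\bigl(\sum_i\Psi(\nu,S_i)^p\bigr)^{1/p}\le\Psi(\nu,S)\le\sum_i\Psi(\nu,S_i)$.
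\item If $S$ lies in class $k$, then $2^{k/p}\delta(S)\le\Psi(\nu,S)\le2\cdot2^{k/p}\delta(S)$.
\item If $S_k$ is the part of $S$ in class $k$, then $\Psi(\nu,S)\le2p\bigl(\sum_k\Psi(\nu,S_k)^p\bigr)^{1/p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (c) follow from the definition. Part (b) follows from the superadditivity of $t\mapsto t^p$ and Minkowski's inequality. Part (d) is a form of Hardy's inequality. Splitting the integral into the ranges $2^j\le\xi<2^{j+1}$ and using Minkowski's inequality, we get
\[
\Psi(\nu,S)\le\Bigl(\sum_{j\in\mathbb Z}2^j\Bigl(\sum_{i\ge0}\delta(S_{j+i})\Bigr)^p\Bigr)^{1/p}\le\sum_{i\ge0}2^{-i/p}\Bigl(\sum_k2^k\delta(S_k)^p\Bigr)^{1/p}.
\]
Now apply (c) and $2^{-1/p}\le1-\frac1{2p}$.
\end{proof}

The second tool uses the duality argument of Fefferman and Stein~\cite{FS}.

\begin{lemma}\label{lem:max}
Let $\calL$ be a laminar family and $\theta>0$. For each level $s$, let $Y_s$ be a union of members $C\in\calL$ that satisfy $|C\cap A_s(w)|\ge\theta|C|$. Then $\|\sum_s\delta_s\one_{Y_s}\|_p\le(p/\theta)\Theta$. In particular, $\Gamma\le4p\,\Theta$.
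\end{lemma}

\begin{proof}
Let $g\ge0$ with $\|g\|_{p'}=1$. Each member $C$ used at level $s$ satisfies
\[
\sum_{y\in C}g(y)\le\frac1\theta\sum_{y\in C\cap A_s(w)}Mg(y).
\]
The maximal members used at level $s$ are disjoint. Summing over them and over the levels gives
\[
\Bigl\langle g,\sum_s\delta_s\one_{Y_s}\Bigr\rangle\le\frac1\theta\Bigl\langle Mg,\sum_s\delta_s\one_{A_s(w)}\Bigr\rangle\le\frac p\theta\,\Theta,
\]
by H\"older's inequality and Theorem~\ref{thm:doob}. The first claim follows by duality. For the second, let $\calL$ be the chain of outer balls of $w$. Take $Y_s=O_s(w)$ for $s\in I_w$ and $Y_s=\emptyset$ otherwise, with $\theta=1/4$.
\end{proof}

\subsection{Clusters stay concentrated around their roots}

\begin{lemma}\label{lem:core}
A cluster $C$ created with root $z$ satisfies $|C\cap B_s(z)|\ge\frac23|C|$ at every level $s$ from its creation onwards.
\end{lemma}

\begin{proof}
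We start with two observations about a vertex $v$ at any moment of level $s$. Let $Y(v)$ be the union of $A_s(v)$ and all clusters created so far whose root is at middle distance from $v$ at level $s$. First,
\begin{equation}\label{eq:side}
\text{if $y\notin Y(v)$, the current root of $y$ is close to $v$ when $y\in B_s(v)$, and far from $v$ otherwise.}
\end{equation}
Indeed, the successive roots of $y$ start at $y\notin A_s(v)$ and move in steps of length at most $4r$. None is at middle distance from $v$, so they cannot pass between close and far.

Second, suppose that the lemma holds for the clusters created so far. By Lemma~\ref{lem:mid}, each cluster in the definition of $Y(v)$ has at least two thirds of its vertices in $A_s(v)$. These clusters form a laminar family, so $|Y(v)|\le\frac32|A_s(v)|$.

We now use induction on the levels. The lemma holds for the initial singletons. Since balls only grow, it suffices to check each later cluster when it is created. Suppose $C$ is created for the center $z$ at level $s$, and take $Y(z)$ just before the merges of that level. By~\eqref{eq:side}, $C\triangle B_s(z)\subseteq Y(z)$. As $z$ is pure,
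\[
|C\setminus B_s(z)|+|B_s(z)\setminus C|\le\tfrac32|A_s(z)|\le\tfrac12|B_s(z)|.
\]
This implies $2|C\setminus B_s(z)|\le|C\cap B_s(z)|$.
\end{proof}

Let $Y_s$ be the set $Y(w)$ at the end of level $s$. Applying Lemma~\ref{lem:max} to the family of all clusters ever created, including the singletons, gives
\begin{equation}\label{eq:Y}
\Bigl\|\sum_s\delta_s\one_{Y_s}\Bigr\|_p\le\tfrac32p\,\Theta.
\end{equation}
Errors outside $Y_s$ occur only at the following levels:
\begin{align*}
N&=\{s:w\text{ is not active at level }s\},\\
F&=\{s:w\text{ is pure and $z_s$ is not close to $w$ at level }s\},\\
F'&=\{s:z_s\text{ is far from $w$ at level }s\}.
\end{align*}

\begin{lemma}\label{lem:split}
If $s\notin F'$, then $K_s\setminus B_s(w)\subseteq Y_s$. If $s\notin N\cup F$, then $B_s(w)\setminus K_s\subseteq Y_s$.
\end{lemma}

\begin{proof}
The first claim follows directly from~\eqref{eq:side}. For the second, $w$ is active, so it is close to some center $z$. It is also pure, so $z_s$ is close to $w$. By~\eqref{eq:side}, the root of any $y\in B_s(w)\setminus Y_s$ is close to $w$ as well. Both roots are then within $4r$ of $z$. At the end of the level only one cluster has such a root, so $y\in K_s$.
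\end{proof}

\subsection{The cost of inactive levels}

\begin{lemma}\label{lem:inactive}
$\Psi_w(N)\le300p\,\Gamma$.
\end{lemma}

\begin{proof}
Repeatedly take the first uncovered level $s\in N$, and cover it by an interval $W=[s,t]$ that violates~\eqref{eq:active}. The resulting intervals are disjoint. By Lemma~\ref{lem:psi}(b), each satisfies
\begin{equation}\label{eq:window}
\Psi_w(W)\le25\,\Psi_w(W\cap I_w).
\end{equation}
Let $J_k$ be the $k$-th class of $s\mapsto|O_s(w)|$. It is an interval, since the outer balls grow.

If $W\subseteq J_k$, then~\eqref{eq:window} and Lemma~\ref{lem:psi}(c) give $\delta(W)\le50\,\delta(W\cap I_w)$. So the union $U_k$ of these intervals satisfies $\Psi_w(U_k)\le100\,\Psi_w(J_k\cap I_w)$.

At most two other intervals $W$ meet $J_k$, one at each end. Minkowski's inequality, Lemma~\ref{lem:psi}(b) and~\eqref{eq:window} therefore give
\[
\Bigl(\sum_k\Psi_w(N\cap J_k)^p\Bigr)^{1/p}\le100\,\Gamma+2\Bigl(\sum_W\sum_k\Psi_w(W\cap J_k)^p\Bigr)^{1/p}\le150\,\Gamma.
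\]
Lemma~\ref{lem:psi}(d) completes the proof.
\end{proof}

\subsection{The cost of a drifting root}

It remains to pay for the levels in $F$ and $F'$.

\paragraph{The trail.}
For the analysis we maintain a list of \emph{tokens}, called the trail, which is initially empty. Each token carries a vertex, and we apply notation for vertices to tokens. At level $s$, the trail is updated in three steps.
\begin{enumerate}
\item If $K_s$ is created at level $s$, append a new token carrying $z_s$. This token is \emph{born} at level $s$, and it is active at that level.
\item If some token is close to $w$, delete the last such token and all tokens before it.
\item While two non-adjacent tokens are within distance $4r$, delete the tokens between them.
\end{enumerate}
Let $\tau_1,\dots,\tau_m$ be the trail at the end of level $s$. By induction on $s$, the trail is empty exactly when $z_s$ is close to $w$, and otherwise $\tau_m$ carries $z_s$. Moreover, no token is close to $w$, the first token is within $6r$ of $w$, adjacent tokens are within $4r$, and non-adjacent tokens are more than $4r$ apart. Consequently,
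\begin{equation}\label{eq:trail}
\text{$\tau_1$ and $\tau_2$ are at middle distance from $w$, and $\tau_j$ is at middle distance from $\tau_{j-2}$ for $j\ge3$.}
\end{equation}

\paragraph{Labels.}
Call a level a \emph{reset} if $\tau_1$ or $\tau_2$ exists and is pure at that level. We define offsets, starting from $o_0=0$. At a reset, $o_s=0$. At any other level, $o_s=o_{s-1}+1$ if the first token of the previous trail has been deleted, and $o_s=o_{s-1}$ otherwise. The \emph{label} of $\tau_j$ at level $s$ is $o_s+j$.

The label of a token never increases. Indeed, its position never increases, and whenever the offset grows, its position drops.

Let $S(\tau,i)$ be the set of levels at which $\tau$ is on the trail with label $i$. For fixed $i$, these sets are disjoint. Define
\[
a_i=\Bigl(\sum_\tau\Psi_\tau\bigl(S(\tau,i)\setminus I_\tau\bigr)^p\Bigr)^{1/p},\qquad
b_i=\Bigl(\sum_\tau\Psi_\tau\bigl(S(\tau,i)\cap I_\tau\bigr)^p\Bigr)^{1/p}.
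\]
The next lemma is the reason for the look-ahead in~\eqref{eq:active}.

\begin{lemma}\label{lem:decay}
$\sum_{i\ge1}(a_i+b_i)\le8\Gamma$.
\end{lemma}

\begin{proof}
We prove three bounds:
\begin{equation}\label{eq:rec}
a_1,a_2\le\tfrac43\Gamma,\qquad a_i\le\tfrac43b_{i-2}\ \ (i\ge3),\qquad b_i\le\tfrac1{24}\sum_{j\ge i}a_j.
\end{equation}

A token with label at most $2$ has position at most $2$. If it is pure, then by~\eqref{eq:trail} and Lemma~\ref{lem:mid}, $w$ is impure and $|O_s(\tau)|\le\frac43|O_s(w)|$. Lemma~\ref{lem:psi}(a,b) gives the first bound.

Next, let $i\ge3$ and $s\in S(\tau,i)\setminus I_\tau$. The position of $\tau$ is at least $3$, since otherwise $s$ would be a reset and the label would be at most $2$. Let $\tau^-$ be the token two places before $\tau$. It has label $i-2$. By~\eqref{eq:trail} and Lemma~\ref{lem:mid}, it is impure and $|O_s(\tau)|\le\frac43|O_s(\tau^-)|$.

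We claim that $\tau^-$ depends only on $\tau$ and $i$. Let $s<s'$ be two such levels. The two tokens immediately before $\tau$ at level $s'$ also precede $\tau$ at level $s$. So the earlier of them has label at most $i-2$ at level $s$. As labels never increase, that label is exactly $i-2$, which proves the claim. Hence
\[
\Psi_\tau\bigl(S(\tau,i)\setminus I_\tau\bigr)\le\tfrac43\Psi_{\tau^-}\bigl(S(\tau,i)\setminus I_\tau\bigr),\qquad S(\tau,i)\setminus I_\tau\subseteq S(\tau^-,i-2)\cap I_{\tau^-}.
\]
Summing $p$-th powers over $\tau$ and using Lemma~\ref{lem:psi}(b) gives the second bound.

Finally, the levels at which $\tau$ has label at least $i$, if there are any, form an interval starting at its birth. Applying~\eqref{eq:active} to that interval gives
\[
\Psi_\tau\bigl(S(\tau,i)\cap I_\tau\bigr)\le\tfrac1{24}\sum_{j\ge i}\Psi_\tau\bigl(S(\tau,j)\setminus I_\tau\bigr).
\]
Minkowski's inequality gives the third bound.

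Now put $\alpha=\sum_i2^ia_i$ and $\beta=\sum_i2^ib_i$. Both sums are finite. By~\eqref{eq:rec}, $\beta\le\alpha/12$ and $\alpha\le8\Gamma+\frac{16}3\beta$. So $\alpha\le\frac{72}5\Gamma$, and $\sum_i(a_i+b_i)\le(\alpha+\beta)/2\le8\Gamma$.
\end{proof}

To use this bound, we charge each level to a token on the trail.

\begin{lemma}\label{lem:witness}
Let $\nu$ be a positive function and $S$ a set of levels. Suppose each $s\in S$ has a \emph{witness}, a token $\tau$ on the trail with $\nu(s)\le\frac32|O_s(\tau)|$. Suppose also that within each class of $\nu$, the label of the witness determines the witness. Then $\Psi(\nu,S)\le24p\,\Gamma$.
\end{lemma}

\begin{proof}
Let $S_{k,i}$ consist of the levels of $S$ in class $k$ whose witness has label $i$. These levels have a common witness $\tau$, and $S_{k,i}\subseteq S(\tau,i)$. By Lemma~\ref{lem:psi}(a,b),
\[
\Bigl(\sum_k\Psi(\nu,S_{k,i})^p\Bigr)^{1/p}\le\tfrac32\Bigl(\sum_\tau\Psi_\tau(S(\tau,i))^p\Bigr)^{1/p}\le\tfrac32(a_i+b_i).
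\]
Lemma~\ref{lem:psi}(d) then gives $\Psi(\nu,\bigcup_kS_{k,i})\le3p(a_i+b_i)$. Sum over $i$ and apply Lemma~\ref{lem:decay}.
\end{proof}

\begin{lemma}\label{lem:F}
$\Psi_w(F)\le24p\,\Gamma$.
\end{lemma}

\begin{proof}
Take $\nu(s)=|O_s(w)|$, and let the witness be the first token $\tau_1$. Since $w$ is pure at $s\in F$, Lemma~\ref{lem:mid} and~\eqref{eq:trail} give $\nu(s)\le\frac43|O_s(\tau_1)|$.

Let $s<s'$ be levels of $F$ in the same class. Suppose some $t\in(s,s']$ were a reset. Then a pure token $\tau$ is at middle distance from $w$ at level $t$, and Lemma~\ref{lem:mid} gives
\[
|O_{s'}(w)|\ge|O_t(w)|\ge|B_t(\tau)|\ge3|B_t(w)|\ge3|B_s(w)|\ge\tfrac94|O_s(w)|.
\]
This is impossible within one class. So the offset does not decrease between $s$ and $s'$, and it increases if the first token changes. Different witnesses therefore have different labels, and Lemma~\ref{lem:witness} applies.
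\end{proof}

\begin{lemma}\label{lem:Fprime}
$\bigl\|\sum_{s\in F'}\delta_s\one_{K_s}\bigr\|_p\le24p\,\Gamma$.
\end{lemma}

\begin{proof}
Take $\nu(s)=|K_s|$. Fix a class, which is an interval of levels. Suppose two tokens are born at levels $t<t'$ of this class. Then $K_t\subseteq K_{t'}$, and by Lemma~\ref{lem:core},
\[
|K_t\cap B_t(z_t)|\ge\tfrac23|K_t|>\tfrac13|K_{t'}|\ge|K_{t'}\setminus B_{t'}(z_{t'})|.
\]
The two balls therefore intersect, and the tokens are close from level $t'$ onwards. Non-adjacent tokens are more than $4r$ apart, so the trail never holds more than two tokens born in this class.

Let $s\in F'$ lie in the class. The last token is far from $w$, so by~\eqref{eq:trail} the trail has at least three tokens. Let the witness be the last token $\tau$ on the trail that was born before the class began. It is within $8r$ of $z_s$, so $B_s(z_s)\subseteq O_s(\tau)$. Lemma~\ref{lem:core} gives $\nu(s)\le\frac32|O_s(\tau)|$.

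Suppose a later level of the class has a different witness. That token already precedes $\tau$ at level $s$. Its label is then smaller than the label of $\tau$ at level $s$, and it stays so. Thus Lemma~\ref{lem:witness} applies.
\end{proof}

\subsection{Wrapping up: Proof of Lemma~\ref{lem:main}}

By Lemma~\ref{lem:split} and $B_s(w)\subseteq O_s(w)$,
\[
\Bigl\|\sum_s\delta_s\one_{K_s\triangle B_s(w)}\Bigr\|_p\le\Bigl\|\sum_s\delta_s\one_{Y_s}\Bigr\|_p+\Psi_w(N)+\Psi_w(F)+\Bigl\|\sum_{s\in F'}\delta_s\one_{K_s}\Bigr\|_p.
\]
By~\eqref{eq:Y} and Lemmas~\ref{lem:inactive}, \ref{lem:F} and~\ref{lem:Fprime}, the right side is at most $\frac32p\,\Theta+348p\,\Gamma$. Since $\Gamma\le4p\,\Theta$, it is at most $1400p^2\Theta$. \qed

\section{Tree Metrics}\label{sec:tree}

We now prove the remaining case of Theorem~\ref{thm:fit}. A tree metric consists of the distances among $V$ in a tree with nonnegative edge lengths, which may have additional nodes. A \emph{point} of the tree may lie inside an edge. We set $D(v,v)=0$.

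\subsection{Algorithm}

The algorithm first estimates the depth of every vertex, and then fits a tree with those depths. The next two lemmas describe these steps.

\begin{lemma}\label{lem:depth}
From $D$ one can compute in polynomial time a function $h:V\to\R_{\ge0}$ with the following property. For every tree metric $T^*$ there is a point $o$ of $T^*$ such that
\[
|h(v)-T^*(o,v)|=O(e(v)+\bar e)\qquad\text{for all }v\in V,
\]
where $e(v)=\frac1n\sum_u|T^*(u,v)-D(u,v)|$ and $\bar e=\frac1n\sum_ve(v)$.
\end{lemma}

\begin{lemma}\label{lem:reduce}
From $D$ and $h:V\to\R_{\ge0}$ one can compute in polynomial time a tree metric $T$ with the following property. For any tree metric $T^*$ and any point $o$ of $T^*$, put
\begin{gather*}
\Delta(v)=|h(v)-T^*(o,v)|,\qquad\tilde e(u,v)=|T^*(u,v)-D(u,v)|+\Delta(u)+\Delta(v),\\
\tilde c(v)=\sum_{u\ne v}\tilde e(u,v)^p.
\end{gather*}
Then $f(\cost_T)^{1/p}\le O(p^4)\,f(\tilde c)^{1/p}$ for every monotone symmetric norm $f$.
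\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:fit} for tree metrics]
Apply the two lemmas in turn. Fix $T^*$, and let $\bar c$ be the average of $\cost_{T^*}(v)$ over all $v$. Jensen's inequality gives $n\,e(v)^p\le\cost_{T^*}(v)$ and $n\,\bar e^{\,p}\le\bar c$. Hence, for an absolute constant $C$,
\[
\tilde c(v)\le3^p\Bigl(\cost_{T^*}(v)+n\Delta(v)^p+\sum_u\Delta(u)^p\Bigr)\le C^p\bigl(\cost_{T^*}(v)+\bar c\bigr).
\]
By Lemma~\ref{lem:major}, $f(\bar c\,\one_V)\le f(\cost_{T^*})$. So $f(\tilde c)\le2C^pf(\cost_{T^*})$, and the theorem follows.
\end{proof}

\subsection{Fitting a tree with given depths}

For a point $o$ of $T^*$, write $h^*(v)=T^*(o,v)$ and
\[
(u|v)=\tfrac12\bigl(h^*(u)+h^*(v)-T^*(u,v)\bigr).
\]
This is the length of the common part of the paths from $o$ to $u$ and to $v$. Therefore
\begin{equation}\label{eq:gromov}
0\le(u|v)\le\min\{h^*(u),h^*(v)\},\qquad(u|v)\ge\min\{(u|y),(y|v)\}.
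\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:reduce}]
We adapt the transformation of~\cite{ABFPT}. Let $D'(u,v)=D(u,v)-h(u)-h(v)$, and let $U$ be the output of our ultrametric algorithm on $D'$. By~\eqref{eq:gromov}, the function $U^*(u,v)=-2(u|v)$ satisfies the ultrametric inequality. Also $|U^*-D'|\le\tilde e$. So the cost vector $c'$ of $U$ with respect to $D'$ satisfies $f(c')^{1/p}\le O(p^4)f(\tilde c)^{1/p}$.

Clip $U(u,v)$ to the interval $[-2\min\{h(u),h(v)\},0]$, obtaining
\[
\bar U(u,v)=\max\bigl\{\min\{U(u,v),0\},\ -2h(u),\ -2h(v)\bigr\}.
\]
This function still satisfies the ultrametric inequality. Take a segment of length $h(v)$ for each $v$, and glue the segments of $u$ and $v$ along initial parts of length $-\bar U(u,v)/2$. The ultrametric inequality makes the gluing consistent. The far ends of the segments realize the tree metric $T(u,v)=h(u)+h(v)+\bar U(u,v)$.

By~\eqref{eq:gromov}, $U^*(u,v)$ is within $2\Delta(u)+2\Delta(v)$ of the clipping interval. So $|\bar U-U^*|\le|U-U^*|+2\tilde e$ on every pair, and
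\[
|T-D|=|\bar U-D'|\le|U-D'|+4\tilde e.
\]
Thus $\cost_T\le2^p(c'+4^p\tilde c)$, which proves the lemma.
\end{proof}

\subsection{Estimating the depths}

\begin{proof}[Proof of Lemma~\ref{lem:depth}]
We compute $h$ in three steps.
\begin{enumerate}
\item For each $a\in V$, apply Lemma~\ref{lem:reduce} with $p=1$ and depths $D(a,\cdot)$. Among the resulting trees, let $T_0$ have the least total error.
\item Let $o_0$ be a centroid of $T_0$, that is, a node whose removal leaves at most $n/2$ vertices of $V$ in each component. Put $h_0(v)=T_0(o_0,v)$.
\item Let $h(v)$ be the $\lceil n/16\rceil$-th largest of the numbers $D(u,v)-h_0(u)$, $u\in V$, or $0$ if that number is negative.
\end{enumerate}

Fix $T^*$. Let $\xi(u,v)=|T_0(u,v)-T^*(u,v)|$, and let $\eta$ be its average over all $n^2$ ordered pairs. Some $a$ has $e(a)\le\bar e$. For this $a$, Lemma~\ref{lem:reduce} with $o=a$ and $f=\ell_1$ bounds the total error by $O(n^2\bar e)$. Hence $\eta=O(\bar e)$.

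\emph{Choosing $o$.} Call an ordered pair $(a,b)$ \emph{split} if its path in $T_0$ contains $o_0$. At least half of all ordered pairs are split. So some split pair satisfies
\[
\xi(a,b)+\tfrac1n\sum_v\bigl(\xi(a,v)+\xi(b,v)\bigr)\le6\eta.
\]
In any tree $T$, the point on the path from $a$ to $b$ at distance $\lambda$ from $a$ has distance
\[
\max\{T(a,v)-\lambda,\ T(b,v)-T(a,b)+\lambda\}
\]
from $v$. Let $o$ be the point of $T^*$ on this path with $\lambda=\min\{h_0(a),T^*(a,b)\}$. Then $|\lambda-h_0(a)|\le\xi(a,b)$. Comparing the formula in the two trees gives
\[
|h_0(v)-h^*(v)|\le\xi(a,v)+\xi(b,v)+2\xi(a,b).
\]
So the average of $|h_0-h^*|$ is at most $12\eta$.

\emph{Many paths from each vertex pass near $o$.} A split pair $(u,u')$ satisfies
\[
2(u|u')\le|h_0(u)-h^*(u)|+|h_0(u')-h^*(u')|+\xi(u,u').
\]
The average of $(u|u')$ over the split pairs is therefore at most $25\eta$. By Markov's inequality, at least $n^2/4$ ordered pairs have $(u|u')\le50\eta$. Fix $v$, and let $S_v=\{u:(u|v)\le50\eta\}$. By~\eqref{eq:gromov}, each of these pairs has an end in $S_v$. Hence $|S_v|\ge n/8$.

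\emph{The quantile.} For every $u$ we can write
\[
D(u,v)-h_0(u)=h^*(v)-2(u|v)+\zeta_u,
\]
where the average of $|\zeta_u|$ is at most $\mu=e(v)+12\eta$. Fewer than $n/16$ vertices have $|\zeta_u|>16\mu$. So fewer than $n/16$ of the numbers $D(u,v)-h_0(u)$ exceed $h^*(v)+16\mu$. Looking at $S_v$, more than $n/16$ of them are at least $h^*(v)-100\eta-16\mu$. Since $h^*(v)\ge0$, we conclude that
\[
|h(v)-h^*(v)|\le100\eta+16\mu=O(e(v)+\bar e).\qedhere
\]
\end{proof}

\section{A Lower Bound for Smaller Outer Exponents}\label{sec:lower}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $V=\{u,v\}\cup A\cup A'$ with $|A|=|A'|=m$. Put $\Lambda=m^{(1/p+1/q)/2}$, with $m$ large enough that $\Lambda\ge4$. Let $D$ equal $1$ inside $A$, inside $A'$ and on the pair $uv$. Let it equal $\Lambda$ between $u$ and $A$ and between $v$ and $A'$. All other distances are $\Lambda+1$.

There are two simple ways to make $D$ an ultrametric. Raising $D(u,v)$ to $\Lambda+1$ shows that the optima for $\|\cdot\|_{p,q}$ and $\|\cdot\|_{q,q}$ are $O(\Lambda)$. Raising every distance $\Lambda$ to $\Lambda+1$ shows that the optimum for $\|\cdot\|_{p,p}$ is $O(m^{1/p})$. Every ultrametric is a tree metric, so it suffices to prove the lower bound for an arbitrary tree metric $T$.

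If $T(u,v)\ge\Lambda/2$, then $\|T-D\|_{p,p}\ge\Lambda/4$, and $T$ loses a factor $\Omega(\Lambda/m^{1/p})$.

Otherwise, take $a\in A$ and $a'\in A'$. Suppose that every distance involving $a$ or $a'$ has error below $1/4$. Then
\begin{align*}
T(u,a')+T(v,a)&>2\Lambda+\tfrac32,\\
T(u,a)+T(v,a')&<2\Lambda+\tfrac12,\\
T(u,v)+T(a,a')&<\tfrac32\Lambda+\tfrac54.
\end{align*}
In a tree metric the largest of these three sums is attained at least twice, so this is impossible. Hence every vertex of $A$, or every vertex of $A'$, has a distance with error at least $1/4$. Both $\|T-D\|_{p,q}$ and $\|T-D\|_{q,q}$ are then at least $m^{1/q}/4$, and $T$ loses a factor $\Omega(m^{1/q}/\Lambda)$.

In either case the loss is $\Omega(m^{(1/q-1/p)/2})$, and $n=2m+2$.
\end{proof}

\end{document}
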